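\documentclass[a4paper,10pt]{amsart}
\usepackage{amsmath,amssymb,fullpage,enumerate}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{note}[theorem]{Note}
\newtheorem*{remark*}{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\GSp}{GSp}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Sel}{Sel}
\DeclareMathOperator{\Frac}{Frac}
\DeclareMathOperator{\Frob}{Frob}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\wt}{wt}
\newcommand{\QQ}{\mathbf{Q}}
\newcommand{\ZZ}{\mathbf{Z}}
\newcommand{\Qp}{\QQ_p}
\newcommand{\Zp}{\ZZ_p}
\newcommand{\Af}{\mathbf{A}_{\mathrm f}}
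\newcommand{\VV}{\mathbb{V}}
\newcommand{\MM}{\mathbb{M}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\bz}{\mathbf{z}}
\newcommand{\bj}{\mathbf{j}}
\newcommand{\Gh}{\widehat{G}}
\newcommand{\Hf}{H^1_{\mathrm f}}
\newcommand{\upi}{\underline{\pi}}
\newcommand{\usi}{\underline{\sigma}}
\newcommand{\uet}{\underline{\eta}}
\newcommand{\sph}{\mathrm{sph}}
\newcommand{\new}{\mathrm{new}}
\newcommand{\sff}{\mathsf{f}}
\newcommand{\sft}{\mathsf{t}}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\title{On the Bloch--Kato conjecture for the critical twists of $\GSp(4)\times\GL(2)$}
\author{Claude}
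\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove the Bloch--Kato conjecture in analytic rank zero for every critical twist, by every Dirichlet character, of the degree 8 Galois representation attached to a cusp form on $\GSp_4\times\GL_2$ whose $\GL_2$ weight is small relative to its $\GSp_4$ weight. The $\GSp_4$ form is assumed to be Klingen-ordinary at $p$. The $\GL_2$ form may have any slope, and nothing is assumed about the residual representation. The proof rests on a vanishing criterion for Selmer groups which compares the tame twists of an Euler system with one another.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

If $V$ is a geometric $p$-adic Galois representation and $L(V^*(1),0)$ is critical and non-zero, then the Bloch--Kato conjecture predicts that $\Hf(\QQ,V)=0$. We consider the 8-dimensional representations
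\[ V=V(\pi)^*\otimes V(\sigma)^*(\psi)(-j). \]
Here $\pi$ is a cuspidal representation of $\GSp_4$ of weight $(r_1,r_2)$, $\sigma$ is generated by a newform of weight $t_2+2$ with $t_2\le r_1-r_2-1$, and $\psi$ is a Dirichlet character. The critical twists are given by
\[ r_2+t_2+2\le j\le r_1+1. \]
Loeffler and Zerbes \cite[Theorem 11.7.1]{LZ21} proved the predicted vanishing at the endpoint $j=r_1+1$. They assume that $\pi$ and $\sigma$ are ordinary, $p$-regular and deformable, and that $V$ has big image and is $p$-distinguished. The big image condition excludes, for example, all pairs with trivial central characters.

In this paper we treat the whole critical interval, including its centre, and all characters $\psi$. Our main result, Theorem \ref{thm:main}, shows that
\[ \Hf(\QQ,V)=\Hf(\QQ,V^*(1))=0 \]
for every non-central critical $j$, and for the central $j$ if the $L$-value is non-zero. We take $p$ odd, with $\pi$ and $\sigma$ unramified and $p$-regular at $p$, and $\pi$ Klingen-ordinary. Neither Siegel-ordinarity of $\pi$ nor ordinarity of $\sigma$ is needed, and $\sigma$ may have weight one (with a mild restriction on real multiplication). There is no $p$-distinction condition. The big image condition is replaced by an irreducibility condition in characteristic 0, which holds for all $\sigma$ once $V(\pi)$ is irreducible on every open subgroup.

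We take three results from the literature: the tame norm relations of Hsu--Jin--Sakamoto \cite{HJS}, the regulator formula of Loeffler--Zerbes \cite{LZ20b}, and the four-variable $p$-adic $L$-function of Graham--Rockwood \cite{GR}. The main new input is Theorem \ref{thm:criterion}. It concerns an Euler system over a disc, and says that the Selmer group at the centre of the disc vanishes if, at $p$, each tame twist of the Euler system is a multiple of the bottom class. The classes themselves may vanish to any order at the centre. To apply it, we join the given critical point to infinitely many motivic points by a single curve, and interpolate the motivic classes along this curve. The regulator formula then identifies the multiples in question as ratios of $p$-adic $L$-functions. All periods and Euler factors cancel in these ratios. So we need no Eichler--Shimura isomorphism in families, no Perrin-Riou map and no triangulation, and this is what allows positive slopes.

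Several ideas are borrowed. Dividing an Euler system by its order of vanishing is the leading term argument of \cite{LZ20a,LZ21}. Ultrafilters of auxiliary primes are used in \cite{Sw,LZ25}. The device of varying a tame Bockstein map by commutators, in order to avoid big image hypotheses, is developed by Xu \cite{Xu} at the prime $(\varpi)$ of the cyclotomic Iwasawa algebra, for residually irreducible representations; he credits it to 2026 preprints of OpenAI and of Fan--Wan. Our \S\ref{ss:forms} and Lemma \ref{lem:massey} are a characteristic 0 version of it. The coefficient modules of \S\ref{ss:branching} follow Rockwood \cite{Roc}. Finally, \cite{GR} announces a sequel on reciprocity laws in Coleman families and non-ordinary cases of the Bloch--Kato conjecture, which we have not seen.

\begin{remark*}
The statement one would like has no hypothesis at $p$, and we do not reach it. Theorem \ref{thm:criterion} assumes no ordinarity, but the regulator formula is known only for Klingen-ordinary $\pi$, and a family of positive Klingen slope contains no such points. We also do not treat representations ramified at $p$ (apart from the twist $\psi$), or weights with $t_2\ge r_1-r_2$.
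\end{remark*}

\section{Preliminaries}

We fix an odd prime $p$ and a finite extension $L/\Qp$, with integers $\cO$, which we enlarge when necessary. The cyclotomic character $\varepsilon$ has Hodge--Tate weight $+1$. Dirichlet characters are viewed as Galois characters via arithmetic Frobenius.

\subsection{Groups}

Let $G=\GSp_4$, defined by the antidiagonal form of \cite[\S2.1]{LZ21}, with multiplier $\mu$. Let $H=\GL_2\times_{\GL_1}\GL_2$, embedded in $G$ so that the first factor acts on $\langle e_1,e_4\rangle$ and the second on $\langle e_2,e_3\rangle$. We set $\Gh=G\times\GL_2$, with upper-triangular Borel subgroup $B$, and embed $H$ in $\Gh$ by $h\mapsto(h,h_2)$.

\subsection{Automorphic representations}\label{ss:auto}

Let $\pi$ be a globally generic cuspidal representation of $G$, cohomological of weight $(r_1,r_2)$ with $r_1\ge r_2\ge0$. We suppose it is of general type, so its transfer to $\GL_4$ is cuspidal. Let $\sigma$ be generated by a newform of weight $t_2+2\ge1$. Normalisations are as in \cite{LZ21}, and $\Pi,\Sigma$ are the unitary twists. We put
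\[ m_1=r_2+1,\qquad m_2=r_1+2,\qquad m_3=t_2+1,\qquad w=m_1+m_2+m_3, \]
and assume throughout that $t_2\le r_1-r_2-1$, that is,
\begin{equation}\label{eq:f}
m_1+m_3<m_2.
\end{equation}
The Hodge--Tate weights of $V(\pi)^*$ are $0,m_1,m_2,m_1+m_2$, and those of $V(\sigma)^*$ are $0,m_3$. Both representations are pure at every finite place away from $p$ \cite{Car}.

We assume that $\pi$ and $\sigma$ are unramified at $p$. Their Hecke parameters $(\alpha,\beta,\gamma,\delta)$ and $(\fa,\fb)$, ordered by increasing valuation, are Weil numbers of weights $m_1+m_2$ and $m_3$. We also assume that $\pi$ is \emph{Klingen-ordinary}: $v_p(\alpha\beta)=m_1$. Then the $(\alpha,\beta)$-part of $\mathbf D_{\mathrm{cris}}(V(\pi))$ is weakly admissible, so it defines a 2-dimensional $G_{\Qp}$-subrepresentation $V^{(2)}(\pi)$ of $V(\pi)$.

\begin{definition}
The pair $(\pi,\sigma)$ is \emph{$p$-regular} if $\alpha\ne\beta$ and $\fa\ne\fb$, and if, when $t_2=-1$, the form $\sigma$ has no real multiplication by a field in which $p$ splits.
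\end{definition}

\subsection{Critical twists}

Let $\psi$ be a Dirichlet character, and let $j$ be \emph{critical}, meaning that $m_1+m_3\le j\le m_2-1$. We set
\[ V=V(\pi)^*\otimes V(\sigma)^*(\psi)(-j),\qquad V^-=V^{(2)}(\pi)^*\otimes V(\sigma)^*(\psi)(-j), \]
and let $V^+$ be the kernel of $V\to V^-$. Then $V$ has weight $2j-w$, and $L(V^*(1),0)$ is the value of $L(\Pi\times\Sigma\times\psi,s)$ at $s=j+1-\tfrac w2$. The dual $V^*(1)$ is of the same form, with $j$ replaced by $w-1-j$ and $\psi$ by another character.

\begin{lemma}\label{lem:local}
Suppose $2j\ge w-1$.
\begin{enumerate}[(i)]
\item $H^0(\Qp,V^-)=0$, and $\Hf(\Qp,V)$ is the kernel of $H^1(\Qp,V)\to H^1(\Qp,V^-)$.
\item For $v\ne p$ we have $\Hf(\QQ_v,V)=H^1(\QQ_v,V)$.
\item $\dim\Hf(\QQ,V)=\dim\Hf(\QQ,V^*(1))$.
\end{enumerate}
\end{lemma}

\begin{proof}
The Hodge--Tate weights of $V^-$ are at most $m_1+m_3-j\le0$, and those of $V^+$ are at least 1. An invariant vector in $V^-$ would force $j=m_1+m_3$, and also $2j=w$ by purity; this contradicts \eqref{eq:f}. Hence $\Hf(\Qp,V^-)=0$, and $\Hf(\Qp,V)$ lies in the kernel in (i). Since $V^*(1)$ has negative weight, local duality gives $H^2(\Qp,V^+)=0$, and $H^2(\QQ_v,V)=0$ for $v\ne p$. The first vanishing shows that both spaces in (i) have dimension 4. The second gives (ii). As $V(\sigma)$ is odd, complex conjugation fixes a subspace of $V$ of dimension 4, and (iii) follows from the Greenberg--Wiles formula.
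\end{proof}

\subsection{Galois images}

\begin{definition}
We say $V$ satisfies \textup{(Irr)} if it is absolutely irreducible, and there is no non-zero symmetric Galois-equivariant pairing $V\times V\to L(1)$.
\end{definition}

The second condition is automatic unless $2j=w-1$.

\begin{lemma}\label{lem:irr}
If $V(\pi)$ is absolutely irreducible on every open subgroup of $G_\QQ$, then $V$ satisfies \textup{(Irr)}.
\end{lemma}

\begin{proof}
The derived Lie algebra of the algebraic monodromy group of $V(\pi)$ is either $\mathfrak{sp}_4$, or $\mathfrak{sl}_2$ acting by $\operatorname{Sym}^3$. So the non-trivial constituents of $\End V(\pi)$ have dimensions $5,10$ or $3,5,7$. In the second case $m_2=2m_1$, and the 3-dimensional constituent has Hodge--Tate weights $0,\pm m_1$. No finite-order twist of it occurs in $\End V(\sigma)$, since $m_3\ne m_1$ by \eqref{eq:f}. Therefore, for $\nu$ of finite order, every equivariant map $V\to V\otimes\nu$ is the identity on the first tensor factor.

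Taking $\nu=1$ gives absolute irreducibility. It also follows that a pairing $V\times V\to L(1)$ is the product of the symplectic form on $V(\pi)^*$ and a pairing on the other factor. If the product is symmetric, the second pairing is alternating. Both factors then have odd multiplier, so the product has even multiplier, whereas $\varepsilon$ is odd.
\end{proof}

For a finite set of primes $S\ni p$, let $G_S$ be the Galois group of the maximal extension of $\QQ$ unramified outside $S\cup\{\infty\}$. Let $G_S^\circ\subset G_S$ be the subgroup fixing the field $\QQ(\mu_{p^\infty},v^{1/p^\infty}:v\in S)$.

\begin{lemma}\label{lem:g}
If $V$ is irreducible and unramified outside $S$, then some $g\in G_S^\circ$ has no non-zero fixed vector in $V$.
\end{lemma}

\begin{proof}
Let $\mathbf G\supset\mathbf H$ be the Zariski closures of the images of $G_S$ and $G_S^\circ$ on $V\oplus L(1)$. Over $\mathbf C_p$, the reductive group $\mathbf G$ contains the Hodge--Tate cocharacter $h$ \cite{Ser}. It also contains the central cocharacter $m$ giving the weights. Indeed, by purity $m$ respects every multiplicative relation among the eigenvalues of a Frobenius element.

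Consider a representation of $\mathbf G/\mathbf H$. It is a semisimple Hodge--Tate representation of $G_S/G_S^\circ\cong\Zp(1)^S\rtimes\Zp^\times$. The normal subgroup $\Zp(1)^S$ acts semisimply, and each of its elements is conjugate to all its $\Zp^\times$-powers, so it acts through a finite quotient. Hence an open subgroup acts by powers of $\varepsilon$, and on these $2h+m$ is trivial. Thus $2h+m$ is a cocharacter of $\mathbf H$.

Its weights on $V$ are $\pm m_1\pm m_2\pm m_3$, which are non-zero by \eqref{eq:f}. So $\det(g-1\mid V)$ is not identically zero on $\mathbf H$, nor on the dense subgroup given by $G_S^\circ$.
\end{proof}

\section{Summary of results on regulators and $p$-adic $L$-functions}\label{s:summary}

\subsection{Motivic classes}

For integers $(r_1,r_2,t_2,j)$ we put
\begin{equation}\label{eq:n}
n_1=r_2+t_2+1-j,\quad n_2=j-1-r_2,\quad n_3=r_1+1-j,\quad n_4=j-1-t_2,
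\end{equation}
and $t_1=n_1+n_3$. Motivic classes exist when all the $n_i$ are non-negative, whereas a critical twist has $n_1<0$. We call the weight \emph{geometric} if all $n_i\ge2$; the margin absorbs the side conditions in the results below. In this subsection and the next, $\pi$ and $\sigma$ are as in \S\ref{ss:auto} and the weight is geometric.

A \emph{test datum} is an element of $\cW(\pi_{\mathrm f})\otimes\cS(\Af^2)\otimes\cW(\sigma_{\mathrm f})$, where $\cW(-)$ is the Whittaker model. Pushing forward Eisenstein classes of weight $t_1$ from $H$ to $\Gh$ gives a linear map
\[ \tau\longmapsto z(\tau)\in H^1\big(\QQ,V(\pi)^*\otimes V(\sigma)^*(-j)\big), \]
which is $H(\Af)$-invariant up to a power of $\|\det\|$; see \cite{HJS} and \cite[\S3.6]{LZ20b}. A prime-to-$p$ datum is \emph{standard} if it has the form $\gamma_0W_\pi^{\new}\otimes\Phi\otimes W_\sigma^{\new}$, with $\gamma_0$ and $\Phi$ non-trivial only at the primes dividing the levels, as in \cite[\S10.2]{LZ21}. It is determined by the pair $(\gamma_0,\Phi)$, so it makes sense in families.

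\begin{proposition}[{\cite[\S\S3.7--3.8]{LZ20b}}]\label{prop:mult1}
The classes $z(\tau)$ lie in $H^1_{\mathrm e}$ at $p$. The space of functionals on test data at $p$ having the same equivariance as $z$ is one-dimensional, spanned by a functional $\tilde Z_p$ with value 1 on the spherical datum. In particular
\[ z(\tau_p\tau^p)=\tilde Z_p(\tau_p)\,z(\tau_p^{\sph}\tau^p). \]
\end{proposition}

For a prime $\ell$, let $K_\ell^1\subset\Gh(\ZZ_\ell)$ be the subgroup where $\mu\equiv1\bmod\ell$. Shrinking the level to $K^1_\ell$ amounts to base change to $\QQ(\mu_\ell)$.

\begin{theorem}[{\cite[\S\S7.2, 7.4, 8]{HJS}}]\label{thm:tame}
Let $\ell\equiv1\bmod p$ be a prime not dividing the levels. There is an element $\xi_\ell$ of $\cS(\QQ_\ell^2)\otimes C_c^\infty(\Gh(\QQ_\ell)/K_\ell^1)$ with the following properties.
\begin{enumerate}[(i)]
\item It is integral: the pushforward it defines is a $\Zp$-linear combination of pushforwards of Eisenstein classes attached to $\Zp$-valued Schwartz functions.
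\item Using $\xi_\ell$ in place of the spherical datum at $\ell$ gives a class over $\QQ(\mu_\ell)$ whose norm to $\QQ$ is the original class multiplied by $\det\big(1-\Frob_\ell^{-1}\mid V(\pi)\otimes V(\sigma)(j+1)\big)$.
\end{enumerate}
\end{theorem}

This is a local statement at $\ell$, so it holds for any data at $p$. The element $\xi_\ell$ does not depend on $\pi$, $\sigma$ or the weights, apart from normalising powers of $\ell$, which interpolate $p$-adically.

\subsection{The regulator formula}

Let $\cW$ be the weight space of characters of $\Zp^\times$. Let $\eta$ be a basis of the $\pi$-eigenspace in coherent $H^2$. For a standard datum $\tau^p$, there is a bounded function $\cL_p(\pi\times\sigma,\eta,\tau^p)$ on $\cW$ constructed in \cite{LPSZ}. We index it so that its value at a critical integer $j$ involves $L(\Pi\times\Sigma,j+1-\frac w2)$.

Let $\eta_{\mathrm{dR}}\in\operatorname{Fil}^{m_1}\mathbf D_{\mathrm{dR}}(V^{(2)}(\pi))$ be the lifting of $\eta$. Let $\omega\in\operatorname{Fil}^{m_3}\mathbf D_{\mathrm{dR}}(V(\sigma))$ be the class of the newform, normalised by its Gauss sum.

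\begin{theorem}[{\cite{LZ20b}, main theorem in case (B), and Proposition 5.1.2}]\label{thm:reg}
There is a constant $C\ne0$, depending only on the weights and on the Hecke parameters at $p$, such that for all standard $\tau^p$ we have
\[ \big\langle\log z(\tau_p^{\sph}\tau^p),\ \eta_{\mathrm{dR}}\otimes\omega\big\rangle=C\cdot\cL_p(\pi\times\sigma,\eta,\tau^p)(j). \]
\end{theorem}

\begin{note}
The preprint \cite{LZ20b} follows the method of an early version of \cite{LZ20a}, and inherits from it an ``eigenspace vanishing conjecture''. The published version of \cite{LZ20a} no longer needs this conjecture (see \S3.1 there). We take the regulator formula as an input, just as \cite{LZ21} does. The value of $C$ plays no role.
\end{note}

\subsection{$P$-adic $L$-functions in families}

Now let $(\pi,\sigma)$ be $p$-regular. We stabilise $\pi$ by $(\alpha,\beta)$ and $\sigma$ by $\fa$. We have $v_p(\alpha)<r_2+1$ and $v_p(\alpha\beta)<r_1+2$, so $\pi$ has small slope in the sense of \cite{GR}.

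\begin{theorem}[{\cite[\S1.1.1 and Theorem A]{GR}}]\label{thm:GR}
There are Coleman families $\upi$ and $\usi$ through these stabilisations, over affinoid discs $U\subset\cW^2$ and $U'\subset\cW$. Fix a basis $\uet$ of the $\upi$-eigenspace in $H^2$. For each standard $\tau^p$ there is an analytic function $\cL_p(\upi\times\usi,\uet,\tau^p)$ on $U\times U'\times\cW$ with the following properties.
\begin{enumerate}[(i)]
\item At a classical Klingen-ordinary point of $U\times U'$ satisfying \eqref{eq:f}, it restricts to the function of \cite{LPSZ} for the specialisations of $\upi$, $\usi$ and $\uet$.
\item Let $j$ be critical and $\psi$ of $p$-power conductor. Its value at $(\pi,\sigma)$ and the character $y\mapsto y^j\psi(y)^{-1}$ is a non-zero multiple of the product of three terms: the partial $L$-value $L^S(\Pi\times\Sigma\times\psi,j+1-\frac w2)$, the local zeta-integrals of $\tau^p$ at the bad primes, and a factor $\mathcal E_p$. The last is non-zero if $\psi\ne1$, and otherwise equals
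\[ \prod_{\varrho\in\{\alpha\fa,\alpha\fb,\beta\fa,\beta\fb\}}\frac{1-p^j/\varrho}{1-\varrho/p^{j+1}}. \]
\end{enumerate}
\end{theorem}

For $t_2\ge0$, \cite{GR} also asks that $V(\sigma)$ be non-split at $p$. This serves only to make the weight map \'etale, which is automatic for our regular stabilisation of slope less than $t_2+1$. We shall also apply the theorem to the families $\usi\otimes\chi$ over $U'$, for $\chi$ of conductor prime to $p$, keeping the same $\uet$.

After shrinking $U$ and $U'$ the slopes are constant. By the classicity theorems, all integer weights far enough from the walls then give stabilisations of representations which are unramified at $p$ and of the original tame levels, with the $\GSp_4$ factor generic and Klingen-ordinary.

\begin{corollary}\label{cor:nonzero}
If $2j\ge w-1$ and $L(\Pi\times\Sigma\times\psi,j+1-\frac w2)\ne0$, then the value in (ii) is non-zero for some standard $\tau^p$.
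\end{corollary}

\begin{proof}
Each $\varrho$ has valuation at most $m_1+m_3\le j$, and complex absolute value $p^{w/2}$. By \eqref{eq:f} it is neither $p^j$ nor $p^{j+1}$. The local $L$-factors have no poles in $\operatorname{Re}(s)\ge\frac12$, by temperedness, so $L^S\ne0$. At each bad prime the zeta-integrals span a fractional ideal containing 1. Modulo the action of $H$, every local datum is a linear combination of standard ones, so some standard datum has non-zero integral.
\end{proof}

\section{Tame deformations and Selmer groups}

This section is purely Galois-cohomological, and its notation is independent of the previous ones except for $G_S$ and $G_S^\circ$.

\subsection{A vanishing criterion}

Let $\Lambda=\cO[[T]]$, and let $\VV$ be a finite free $\Lambda$-module with a continuous action of $G_S$. Suppose given a $G_{\Qp}$-equivariant map $\VV\to\VV^-$ to another finite free $\Lambda$-module. Let $V$ and $V^-$ be the fibres at $T=0$, with $p$ inverted. We write $\partial$ for localisation at $p$ followed by the map induced by $\VV\to\VV^-$, and we set $\cH=H^1(\Qp,\VV^-)$.

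\begin{definition}
Let $\Sel\subset H^1(G_S,V)$ be the kernel of $\partial$. Let $\Sel^*\subset H^1(G_S,V^*(1))$ consist of the classes which are trivial at the primes of $S-\{p\}$, and orthogonal at $p$ to the kernel of $H^1(\Qp,V)\to H^1(\Qp,V^-)$.
\end{definition}

We assume the following:
\begin{itemize}
\item[(H1)] $V$ satisfies (Irr) and has dimension greater than 1, and both $V$ and $V^*(1)$ have infinite image;
\item[(H2)] some $g\in G_S^\circ$ has $V^g=0$;
\item[(H3)] $H^0(\Qp,V^-)=0$, and $\dim\Sel=\dim\Sel^*$.
\end{itemize}
Since $H^0(G_S,V)$ and $H^0(\Qp,V^-)$ vanish, the modules $H^1(G_S,\VV)_{(T)}$ and $\cH_{(T)}$ are free over the discrete valuation ring $\Lambda_{(T)}$.

For a prime $\ell\notin S$ with $\ell\equiv1\bmod p$, let $\Delta_\ell$ be the largest $p$-group quotient of $\Gal(\QQ(\mu_\ell)/\QQ)$ in which all primes of $S$ split. We let Galois act on $\VV[\Delta_\ell]$ through the tautological character.

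\begin{theorem}\label{thm:criterion}
Suppose given classes $\bz_1\in H^1(G_S,\VV)$ and $\bz_\ell\in H^1(G_{S\cup\{\ell\}},\VV[\Delta_\ell])$, for all such $\ell$, satisfying:
\begin{enumerate}[(a)]
\item the augmentation of $\bz_\ell$ is $\det(1-\Frob_\ell^{-1}\mid\VV^*(1))\cdot\bz_1$;
\item $\partial\bz_1$ is not $\Lambda$-torsion;
\item for every character $\chi$ of $\Delta_\ell$, the element $\partial\bz_\ell^\chi$ of $\cH_{(T)}\otimes_LL(\chi)$ is a multiple of $\partial\bz_1$ by an element of $\Lambda_{(T)}\otimes_LL(\chi)$.
\end{enumerate}
Then $\Sel=\Sel^*=0$.
\end{theorem}

Condition (c) makes sense because $\chi$ is trivial on $G_{\Qp}$. The proof occupies the rest of this section.

\subsection{A family of bilinear forms}\label{ss:forms}

Choose cocycles representing bases of $H^1(G_S,V)$ and $\Sel^*$, and identify these spaces with the spans of the chosen cocycles. For $a\in H^1(G_S,V)$ and $b\in\Sel^*$, the class $a\cup b\in H^2(G_S,L(1))$ has trivial invariants away from $p$. By reciprocity it has trivial invariant at $p$ too, so it is zero. Choose continuous cochains $e=e_{a,b}$, bilinear in $(a,b)$, with $de=a\cup b$. Explicitly,
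\begin{equation}\label{eq:e}
e(gg')=e(g)+g\,e(g')-\langle a(g),g\,b(g')\rangle.
\end{equation}

\begin{definition}
For $g\in G_S^\circ$ with $V^g=0$, we define a bilinear form on $H^1(G_S,V)\times\Sel^*$ by
\[ \fh_g(a,b)=\big\langle(g-1)^{-1}a(g),\,b(g)\big\rangle-e_{a,b}(g). \]
\end{definition}

\begin{proposition}\label{prop:generic}
Suppose $\Sel^*\ne0$, and let $a_0\in H^1(G_S,V)$ be non-zero. Then $g$ can be chosen so that $\fh_g$ is non-degenerate on $\Sel\times\Sel^*$ and $\fh_g(a_0,-)\ne0$.
\end{proposition}

\begin{proof}
Let $N$ be the kernel of the action of $G_S^\circ$ on $V$. The cocycles $a$ and $b$ restrict to homomorphisms on $N$. For $n,n'\in N$, the commutator $[n,n']$ is killed by $a$ and $b$, and \eqref{eq:e} gives
\[ \fh_{g[n,n']}=\fh_g+\mathfrak c_{n,n'},\qquad \mathfrak c_{n,n'}(a,b)=\langle a(n),b(n')\rangle-\langle a(n'),b(n)\rangle. \]
Let $\mathfrak C$ be the $L$-span of the forms $\mathfrak c_{n,n'}$. Starting from the element in (H2) and multiplying by products of commutators, we attain a Zariski-dense subset of the affine space $\fh_g+\mathfrak C$. The two required conditions are open, so it suffices to show that each holds somewhere on this space.

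We claim that if $a$ and $b$ are both non-zero, then $\mathfrak c(a,b)\ne0$ for some $\mathfrak c\in\mathfrak C$.

First we check that $H^1(G_S/N,V)=0$. The group $G_S/N$ is an extension of the image $\mathcal G$ of $G_S$ on $V\oplus L(1)$ by a subgroup of $\Zp(1)^S$. This subgroup has no non-zero equivariant map to $V$, by irreducibility. The Lie algebra of $\mathcal G$ is reductive and acts semisimply on $V$. It has no invariants, since the image is infinite. So its cohomology vanishes, and $H^1(\mathcal G,V)=0$ by Lazard's theorem. The same argument applies to $V^*(1)$.

Thus $a$ and $b$ are non-zero on $N$. The span of the pairs $(a(n),b(n))$ is then a $G_S$-stable subspace of $V\oplus V^*(1)$ which surjects onto both summands. It is either the whole space or the graph of an isomorphism $\iota$. If all $\mathfrak c_{n,n'}(a,b)$ vanish, it must be a graph, and $\langle u,\iota u'\rangle$ is a symmetric pairing on $V$. This contradicts (Irr), and proves the claim.

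The claim gives the second condition at once. For the first, take $\mathfrak c\in\mathfrak C$ of maximal rank on $\Sel\times\Sel^*$. If it is degenerate, then by (H3) there are non-zero $a$ and $b$ in its left and right kernels. Choose $\mathfrak c'$ with $\mathfrak c'(a,b)\ne0$. Then $\mathfrak c+t\mathfrak c'$ has larger rank for generic $t$, a contradiction. So $\mathfrak c$ is non-degenerate, and hence so is $\fh_g+t\mathfrak c$ for generic $t$.
\end{proof}

\subsection{Patching}

Fix $g\in G_S^\circ$ with $V^g=0$. By Chebotarev's theorem there are primes $\ell_n\notin S$ whose Frobenius elements tend to $g$ in $G_S$, with $p^n$ dividing $\#\Delta_{\ell_n}$.

Let $G_n$ be the largest quotient of $G_{S\cup\{\ell_n\}}$ in which inertia at $\ell_n$ is pro-$p$. Its decomposition group at $\ell_n$ is generated by a Frobenius lift $\sff_n$ and a generator $\sft_n$ of inertia, with $\sff_n\sft_n\sff_n^{-1}=\sft_n^{\ell_n}$. Let $\kappa_n:G_n\to\Delta_{\ell_n}\to\ZZ/p^n$ be the character with $\kappa_n(\sft_n)=1$.

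Fix a non-principal ultrafilter on $\mathbf N$; all limits in $n$ are taken along it. A sequence of continuous homomorphisms $f_n$ from $G_n$ to a fixed finite group has a limit $(g_n)\mapsto\lim f_n(g_n)$, which is a homomorphism on $\prod_nG_n$. Let $\Gamma$ be the completion of $\prod_nG_n$ with respect to the kernels of these limits. Every continuous homomorphism from $\Gamma$ to a finite group is then such a limit.

The sequences above give elements $\sff,\sft\in\Gamma$ and a character $\kappa:\Gamma\to\Zp$ with $\kappa(\sft)=1$. The elements $\sff$ and $\sft$ commute, because $\ell_n\to1$ in $\Zp$. The groups $G_S$ and $G_{\QQ_v}$ have only finitely many homomorphisms to any finite group. Hence we have continuous maps $G_{\QQ_v}\to\Gamma$ for $v\in S$, on which $\kappa$ vanishes, and a surjection $\Gamma\to G_S$. This surjection sends $\sff$ to $g$, and its kernel is the closed normal subgroup generated by $\sft$.

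Consequently, for a $G_S$-module $M$, evaluation at $\sft$ gives an exact sequence
\[ 0\to H^1(G_S,M)\to H^1(\Gamma,M)\to M^g. \]
In particular $H^1(\Gamma,M)=H^1(G_S,M)$ for $M=V$ or $\VV$, and $H^1(\Gamma,M)$ is finite when $M$ is finite. Let $\MM=\VV[[X]]$, with the action of $\Gamma$ twisted by $(1+X)^\kappa$. By d\'evissage and Nakayama's lemma, $H^1(\Gamma,\MM)$ and $H^1(\Gamma,\MM/T)$ are finitely generated over $\Lambda[[X]]$. The twist is trivial at $p$, so $\partial$ maps $H^1(\Gamma,\MM)$ to $\cH[[X]]$.

\begin{lemma}\label{lem:massey}
Let $\tilde a\in H^1(\Gamma,\MM/(T,X^2))[1/p]$ be a lifting of $a\in H^1(G_S,V)$. Suppose that the coefficient of $X$ in $\partial\tilde a$ is zero. Then $\fh_g(a,b)=0$ for all $b\in\Sel^*$.
\end{lemma}

\begin{proof}
Represent $\tilde a$ by a cocycle $a+Xa'$, so that $da'=-\kappa\cup a$. Then
\[ c=a'\cup b-\kappa\cup e_{a,b} \]
is a continuous 2-cocycle on $\Gamma$ with values in $L(1)$. On $G_{\QQ_v}$, for $v\in S$, the cochain $a'$ is a cocycle and $c=a'\cup b$. This class is trivial by the definition of $\Sel^*$, using the hypothesis on $\partial\tilde a$ when $v=p$.

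Scale $c$ so that it takes values in $\cO(1)$. Its local classes remain trivial, since $H^2(\QQ_v,\cO(1))$ is torsion-free. Modulo $p^k$, it is inflated from a finite quotient $Q$ of $\Gamma$. For almost all $n$ (along the ultrafilter), it therefore defines a class in $H^2(G_n,(\cO/p^k)(1))$ whose invariants at $S$ vanish. By reciprocity the invariant at $\ell_n$ vanishes too.

So the map from $G_{\QQ_{\ell_n}}$ to the abelian group $\langle\sff,\sft\rangle\subset Q$ lifts to the central extension of this group defined by $c\bmod p^k$. The lift of $\sft_n$ has $p$-power order, bounded independently of $n$. For large $n$ the tame relation thus shows that the lifts of $\sff_n$ and $\sft_n$ commute. This means that $c(\sff,\sft)\equiv c(\sft,\sff)\bmod p^k$. As $k$ is arbitrary, the two values are equal.

Now $a$, $b$ and $e$ vanish on $\sft$. Hence $c(\sff,\sft)=0$, and $c(\sft,\sff)=\langle a'(\sft),b(g)\rangle-e(g)$. Expanding $a'(\sff\sft)=a'(\sft\sff)$ gives $(g-1)a'(\sft)=a(g)$. So $c(\sft,\sff)=\fh_g(a,b)$.
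\end{proof}

\subsection{Proof of the criterion}

Suppose that $\Sel^*\ne0$. By (b), we may write $\bz_1=T^{k_0}\bz_1'$ in $H^1(G_S,\VV)_{(T)}$, where $\bz_1'$ has non-zero image $a_0\in H^1(G_S,V)$. Choose $g$ as in Proposition \ref{prop:generic} for this $a_0$, and form $\Gamma$. Let $R=\Lambda[[X]]_{(T,X)}$.

\emph{Step 1: $\partial$ is injective on $H^1(\Gamma,\MM/T)\otimes R$.} This is a finitely generated module over the discrete valuation ring $R/T$, and the target $H^1(\Qp,V^-)\otimes_LR/T$ is free. So if the kernel is non-zero, it contains an element which is not divisible by $X$. The reduction of this element modulo $X$ is a non-zero $a\in\Sel$. Lemma \ref{lem:massey} gives $\fh_g(a,-)=0$, contrary to the choice of $g$.

\emph{Step 2: the patched class.} Choose cocycles representing the $\bz_{\ell_n}$, and send $\Delta_{\ell_n}$ to $\Lambda[[X]]/((1+X)^{p^n}-1)$ via $\kappa_n$. In each finite quotient of $\MM$ these cocycles have a limit, and we obtain a class $\bz\in H^1(\Gamma,\MM)$. By (a),
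\[ \bz\equiv P\bz_1\bmod X,\qquad P=\det(1-g\mid\VV)\in\Lambda_{(T)}^\times. \]

Let $\mathcal N\subset\cH$ be the preimage of $\Lambda_{(T)}\partial\bz_1\subset\cH_{(T)}$. This is a finitely generated $\Lambda$-module, hence compact. By (c) and Fourier inversion, $\partial\bz_\ell\in\mathcal N[\Delta_\ell]$. Passing to the limit gives $\partial\bz\in\mathcal N[[X]]$. So $\partial\bz=u\,\partial\bz_1$ in the free module $\cH\otimes_\Lambda R$, for some $u\in R$. As $u\equiv P\bmod X$, the element $u$ is a unit.

\emph{Step 3: division.} Write $\partial\bz_1=T^k\mathbf e$, with $\mathbf e\in\cH_{(T)}$ not divisible by $T$. By Step 1, an element of $H^1(\Gamma,\MM)\otimes R$ whose image under $\partial$ is divisible by $T$ is itself divisible by $T$. Applying this $k$ times, we get
\[ \bz=uT^k\bz',\qquad\partial\bz'=\mathbf e. \]
Modulo $X$, the first equation says that $\bz_1=T^k(\bz'\bmod X)$. The image of $\bz'$ in $H^1(G_S,V)$ is non-zero, because the image of $\mathbf e$ in $H^1(\Qp,V^-)$ is non-zero. Hence $k=k_0$, and this image is $a_0$.

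So $\bz'\bmod(T,X^2)$ is a lifting of $a_0$ whose image under $\partial$ is constant in $X$. By Lemma \ref{lem:massey}, $\fh_g(a_0,-)=0$, which is a contradiction. Thus $\Sel^*=0$, and $\Sel=0$ by (H3). \qed

\section{Families of cohomology classes}\label{s:families}

We return to a $p$-regular pair $(\pi,\sigma)$ as in \S\ref{ss:auto}. Fix a critical $j_0$ with $2j_0\ge w-1$, and a character $\psi$ of $p$-power conductor. We suppose that the corresponding $V$ satisfies (Irr) and has non-zero $L$-value. Fix a standard datum $\tau^p$ as in Corollary \ref{cor:nonzero}, and a prime $c$ not dividing $6p$ or the levels. Let $S$ consist of $p$, $c$ and the primes dividing the levels.

\subsection{A curve in weight space}

Let $x_0\in\cW$ be the character $y\mapsto y^{j_0}\psi(y)^{-1}$. Choose an open disc $\cC\subset\cW$ centred at $x_0$, of radius less than 1, large enough to contain all the integer points of that component of $\cW$. Its ring of functions bounded by 1 is $\Lambda=\cO[[T]]$, with $T(x_0)=0$. Let $\bj:\Zp^\times\to\Lambda^\times$ be the universal character, and $\wt\in\Lambda[1/p]$ its derivative at 1. Thus $\wt(x_0)=j_0$.

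For a large integer $M$, choose a prime $N$ such that $\theta=(p-1)p^M/N$ lies strictly between $\frac12$ and 1. Let $\mathbf s$ be the character $y\mapsto\exp(\theta(\wt-j_0)\log y)$. Writing characters additively, we put
\[ \mathbf r_1=r_1+3\mathbf s,\qquad\mathbf r_2=r_2+\mathbf s,\qquad\mathbf t_2=t_2+\mathbf s. \]
Since $\theta$ is $p$-adically small, $(\mathbf r_1,\mathbf r_2,\mathbf t_2)$ maps $\cC$ into as small a neighbourhood of $(r_1,r_2,t_2)$ as we like. We pull back $\upi$, $\usi$ and the $p$-adic $L$-functions to $\cC$, and define characters $\mathbf n_i$ by \eqref{eq:n}.

Let $x=j\in\cC$ be a positive integer congruent to $j_0$ modulo $N$. There are infinitely many of these. At such a point $\mathbf s$ is the integer $\theta(j-j_0)$, and up to bounded errors
\[ n_1=(2\theta-1)j,\qquad n_2=n_4=(1-\theta)j,\qquad n_3=(3\theta-1)j,\qquad m_2-m_1-m_3=\theta j. \]
So for large $j$ the weight is geometric and satisfies \eqref{eq:f}, and the families specialise to classical $\pi_x$ and $\sigma_x$. We call these the \emph{geometric points} of $\cC$. ``Almost all'' will mean all but finitely many. Note that an element of a finitely generated $\Lambda$-module which vanishes at infinitely many geometric points is torsion.

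\subsection{Galois representations}

The representations $V(\pi)$ and $V(\sigma)$ are absolutely irreducible. So near these points the pseudocharacters of the two families come from Galois representations, which preserve free lattices on a small enough neighbourhood. For $M$ large we obtain free $\Lambda$-modules $V(\upi)$ and $V(\usi)$ with actions of $G_S$. At almost all geometric points $V(\pi_x)$ is absolutely irreducible, so $\pi_x$ is of general type.

\begin{lemma}
There is a free $G_{\Qp}$-stable submodule $V^{(2)}(\upi)\subset V(\upi)$ of rank 2, whose fibres at $x_0$ and at almost all geometric points are the spaces $V^{(2)}(\pi_x)$.
\end{lemma}

\begin{proof}
The character $\det V^{(2)}(\pi_x)$ is the product of $\varepsilon^{-m_1}$ and the unramified character given by the unit $\alpha\beta/p^{m_1}$. So it interpolates to a character $\mathbf d:G_{\Qp}\to\Lambda^\times$. Its Hodge--Tate weight occurs only once in $\bigwedge^2V(\pi_x)$, so the $\mathbf d$-eigenspace in each of these fibres is the line $\bigwedge^2V^{(2)}(\pi_x)$.

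It follows that the $\mathbf d$-eigenspace in $\bigwedge^2V(\upi)$ has rank one. It is saturated, hence free. A generator spans the above line at each of the points in question, so it is decomposable. We take the saturated submodule of rank 2 that it defines. This is reflexive, and hence free.
\end{proof}

\begin{definition}
We set $\VV=V(\upi)^*\otimes V(\usi)^*(-\bj)$ and $\VV^-=V^{(2)}(\upi)^*\otimes V(\usi)^*(-\bj)$.
\end{definition}

Their fibres at $x_0$ are $V$ and $V^-$.

\subsection{Branching laws in families}\label{ss:branching}

Let $g=(g_1,g_2)\in\Gh$. Write the first two columns of $g_1$ as $\mathsf x_1+\mathsf x_2$ and $\mathsf y_1+\mathsf y_2$, according to the decomposition $\langle e_1,e_4\rangle\oplus\langle e_2,e_3\rangle$. Let $\mathsf w$ be the first column of $g_2$, let $\mu=\mu(g_1)$, and let $[\ ,\ ]$ be the determinant pairing. For a row vector $v$ of length 2, we define
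\[ P_1=\frac{(v\mathsf x_1)[\mathsf y_2,\mathsf w]-(v\mathsf y_1)[\mathsf x_2,\mathsf w]}{\mu},\qquad P_2=\frac{[\mathsf x_2,\mathsf w]}{\mu},\qquad P_3=v\mathsf x_1,\qquad P_4=\frac{[\mathsf x_1,\mathsf y_1]}{\mu}. \]
For $h\in H$ and $b\in B$ these functions satisfy
\[ P_i(vh_1^{-1},hgb)=\lambda_i(b)P_i(v,g). \]
Here $(\lambda_1,\dots,\lambda_4)=(b_1b_2b'/\mu,\ b_1b'/\mu,\ b_1,\ b_1b_2/\mu)$, where $b_1,b_2$ are the first two diagonal entries of the $G$-component of $b$, and $b'$ is the first diagonal entry of its $\GL_2$-component. By \eqref{eq:n},
\[ \lambda:=\prod_i\lambda_i^{n_i}=b_1^{r_1}b_2^{r_2}(b')^{t_2}\mu^{1-j}. \]

Let $V_\lambda$ be the algebraic representation of highest weight $\lambda$. If all $n_i\ge0$, then $\prod P_i^{n_i}$ is homogeneous of degree $t_1$ in $v$, and as a function of $g$ it lies in $V_\lambda^\vee$. It therefore defines a non-zero $H$-equivariant map from the $t_1$-th symmetric tensors on row vectors to $V_\lambda^\vee$. By multiplicity one, this is the branching map of \cite[\S2.2]{LZ20b}, up to a scalar.

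Choose $u\in\Gh(\ZZ)$ with $\mu=1$, whose $G$-component has first two columns $e_1+e_3$ and $e_2+e_4$, and with $\mathsf w=(-1,1)^t$. Then all the $P_i$ equal 1 at $((1,0),u)$. Choose $r\ge2$ such that each $(1+p^{r-1}Z)^{\mathbf n_i}$ is given by a series in $\Lambda[[Z]]$; we can take $r$ independent of $M$. We put
\[ I=\{g\in\Gh(\Zp):g\bmod p^r\in B\},\qquad\cX=(1,0)+p^r\Zp^2. \]

\begin{definition}
Let $\cA$ be the module of functions $f:I\to\Lambda$ such that $f(gb)=\prod\lambda_i(b)^{\mathbf n_i}f(g)$ for $b\in B(\Zp)$, and whose restriction to the lower unipotent subgroup lies in $\Lambda[[Z_1,\dots,Z_5]]$. Here the $p^{r-1}Z_i$ are the root coordinates.
\end{definition}

This is a profinite module, on which $I$ acts continuously by left translation; compare \cite[\S2]{Roc}. The $P_i$ take unit values on $\cX\times uI$, and the formula
\begin{equation}\label{eq:F}
v\longmapsto\Big(g\mapsto\prod_iP_i(v,ug)^{\mathbf n_i}\Big)
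\end{equation}
defines a continuous map $\cX\to\cA$, hence a linear map $\Zp[[\cX]]\to\cA$. It is equivariant for the stabiliser of $\cX$ in $H(\Zp)\cap uIu^{-1}$. At a geometric point it is the composite of the $t_1$-th moment map, the branching map translated by $u$, and the inclusion $V_\lambda^\vee\subset\cA_x$.

\subsection{Euler system classes}

At a geometric point, let $W'\in\cW(\pi_{x,p})\otimes\cW(\sigma_{x,p})$ be an $I$-invariant eigenvector for the operators $[IdI]$, with $d$ diagonal and antidominant, which belongs to our stabilisation. It is unique up to scaling for almost all $x$, since the Hecke parameters then have distinct valuations. We set $\tau_p=uW'\otimes\ch(\cX)$.

For a character $\chi$ of $\Delta_\ell$, let $\tau^p_\chi$ be the datum for $\pi_x\times(\sigma_x\otimes\chi)$ obtained from $\tau^p$ by twisting the Whittaker functions of $\sigma_x$ by $\chi\circ\det$, and applying $\xi_\ell$ at $\ell$.

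\begin{proposition}\label{prop:classes}
There are classes $\bz_1$ and $\bz_\ell$ satisfying condition (a) of Theorem \ref{thm:criterion}, such that for almost all geometric points $x$ we have
\[ \bz_1(x)=k_x\,z(\tau_p\tau^p),\qquad\bz_\ell^\chi(x)=k_x\,k_{\ell,\chi}\,z(\tau_p\tau^p_\chi). \]
Here $k_x\ne0$ is independent of $\ell$ and $\chi$, and $k_{\ell,\chi}$ is independent of $x$.
\end{proposition}

\begin{proof}
Let $Y$ be the Shimura variety for $\Gh$ with level $I$ at $p$, and with the new-vector level groups of $\pi$ and $\sigma$ away from $p$. If this level is not neat we pass to a fixed neat subgroup, at the cost of a fixed denominator.

\emph{Pushforward.} A $\Zp$-valued Schwartz function $\Phi^p$ which is spherical at $c$ determines an Eisenstein--Iwasawa class, in the $H^1$ of a modular curve with coefficients in $\Zp[[\cX]](1)$. Its $t$-th moment is the weight $t$ Eisenstein class of $\Phi^p\ch(\cX)$, multiplied by $c^2-c^{-t}\langle c\rangle$ for a central diamond operator $\langle c\rangle$; see \cite{Kin} and \cite[\S\S7, 9]{LSZ}.

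We pull this class back to $H$, apply \eqref{eq:F}, and push forward using $u$ and the data $\tau^p$ and $\xi_\ell$. This gives classes
\[ \mathbf Z_1\in H^5(Y,\cA(3)),\qquad\mathbf Z_\ell\in H^5(Y_{\QQ(\mu_\ell)},\cA(3)), \]
defined on the integral models over $\ZZ[1/S]$ and $\ZZ[1/S\ell]$. By Theorem \ref{thm:tame}(i), one constant independent of $\ell$ clears all denominators.

\emph{Projection.} We use slope decompositions and the control theorem for the cohomology of $\cA$ \cite{Urb,Roc}. Let $\mathcal U$ be the compact operator on $H^i(Y_{\overline\QQ},\cA(3))$ transposed to $[IdI]$, for $d$ strictly antidominant. Let $h$ be the slope of our family. The factor $\mu^{1-\bj}$ is geometrically constant, and the remaining weights vary in a small neighbourhood. So for $M$ large there is a slope $\le h$ decomposition after inverting $p$. The summands $D^i$ of slope $\le h$ are finitely generated over $\Lambda[1/p]$, and the projector is an entire series in $\mathcal U$. At almost all geometric points, $D^i$ specialises to the slope $\le h$ part of $H^i(Y_{\overline\QQ},V_\lambda^\vee(3))$.

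In this classical cohomology, the generalised eigenspace dual to the stabilisation of $\pi_x\times\sigma_x$ is zero for $i\ne4$. For $i=4$ it is one copy of the fibre $\VV_x$. This follows from the K\"unneth formula, the decomposition of $H^3$ for representations of general type \cite[\S10]{LSZ}, and the uniqueness of the new vector in the packet \cite[\S2.7]{LZ21}. Hence the generalised eigenspace of our family in $D^i\otimes\Frac\Lambda$ is zero for $i\ne4$, and 8-dimensional for $i=4$. Comparing traces identifies it with $\VV\otimes\Frac\Lambda$.

Multiply the slope projector by a Hecke operator which projects onto this eigenspace, and clear denominators. We obtain an operator $\mathcal E$ which is a series in $\mathcal U$ with integral Hecke operators as coefficients, tending to 0. It therefore also acts on the arithmetic cohomology groups. After multiplying by a non-zero element of $\Lambda$, it kills $H^5(Y_{\overline\QQ},\cA(3))$. Here we use that a compact torsion abelian group has bounded exponent.

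Now apply the Hochschild--Serre spectral sequence to $\mathcal E\mathbf Z_1$ and $\mathcal E\mathbf Z_\ell$. Compose with a fixed non-zero map $H^4(Y_{\overline\QQ},\cA(3))\to\VV$ factoring through the eigenspace, and project to $\Delta_\ell$ using Shapiro's lemma. This defines $\bz_1$ and $\bz_\ell$.

\emph{Specialisation.} At almost all geometric points the map to $\VV_x$ just constructed is non-zero. By Poincar\'e duality, it is a non-zero multiple of pairing with the vector which is $W'$ at $p$ and new elsewhere. The operator $c^2-c^{-t_1}\langle c\rangle$ acts by a non-zero scalar. This scalar is independent of $\chi$, because $\chi(c)=1$. This gives the stated formulae.

By Theorem \ref{thm:tame}(ii), relation (a) holds at almost all geometric points, hence up to $\Lambda$-torsion. The torsion in $H^1(G_{S\cup\{\ell\}},\VV)$ is killed by $\det(1-g\mid\VV)$, with $g$ as in Lemma \ref{lem:g}. Multiplying all the classes by this element makes (a) exact.
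\end{proof}

\subsection{The local functional at $p$}

\begin{lemma}\label{lem:Zp}
For almost all geometric points we have $\tilde Z_p(\tau_p)\ne0$.
\end{lemma}

\begin{proof}
Let $\mathcal I$ be the twist of $\pi_{x,p}\otimes\sigma_{x,p}$ which occurs in $H^4_c(Y_{\overline\QQ},V_\lambda)$. With this normalisation, $\tilde Z_p$ is an $H(\Qp)$-invariant functional on $\cS(\Qp^2)\otimes\mathcal I$. By Proposition \ref{prop:mult1}, it is enough to construct any invariant functional which is non-zero on $\tau_p$.

The representation $\mathcal I$ is an irreducible unramified principal series. We realise it on functions with $f(gb)=\vartheta(b)^{-1}f(g)$. We may choose the unramified character $\vartheta$ so that $W'$ is the function supported on $IB(\Qp)$ and equal to 1 on $I$. The eigenvalue of $[IdI]$ on $W'$ is then $\vartheta(d)$. The integrally normalised operator is $\lambda(d)^{-1}[IdI]$, and its slope is constant on $\cC$. So for each diagonal $d$, the valuation of $\vartheta(d)/\lambda(d)$ is independent of $x$.

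Put $P_0=\lambda_0=\det(g_2)/\mu(g_1)$. The characters $\lambda_0,\dots,\lambda_4$ form a basis of the character lattice of the diagonal torus. Hence there are unique unramified characters $\nu_0,\dots,\nu_4$ of $\Qp^\times$ for which the integrand in
\[ Z(\Phi\otimes f)=\int_{\Qp^2\times(\Gh/B)(\Qp)}\Phi(v)\,f(g)\,|\mu(g_1)|\prod_{i=0}^4\nu_i\big(P_i(v,g)\big)\,dv\,dg \]
is a density in $g$. By the previous paragraph, $v_p(\nu_i(p))=n_i+O(1)$ for $1\le i\le4$.

We give this integral a meaning as a series in $L$. Represent points of the flag variety by $g\in\Gh(\Zp)$, and split the domain into the shells on which $v_p(P_i)=k_i$ for $1\le i\le4$. The $k_i$ are bounded below on the support of $\Phi$. Each shell is a union of congruence classes of level $\max k_i+O(1)$. So its contribution has valuation at least
\[ \sum_ik_i\,v_p(\nu_i(p))-C_0\max_ik_i-O(1), \]
where $C_0$ is an absolute constant. All the $n_i$ tend to infinity with $j$, so the series converges for almost all $x$.

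The integrand and measure are invariant under $H(\Qp)$. Translating by a fixed element of $H(\Qp)$ changes the $k_i$ by bounded, locally constant amounts. The same estimate shows that the resulting change in the truncated sums tends to 0. Thus $Z$ is invariant. Finally, all the $P_i$ are units on $\cX\times uI$, so $Z(\tau_p)$ is the volume of a non-empty open set.
\end{proof}

\subsection{The reciprocity law}

Let $\cL_1\in\Lambda[1/p]$ be the pullback of $\cL_p(\upi\times\usi,\uet,\tau^p)$. By the choice of $\tau^p$, we have $\cL_1(x_0)\ne0$.

\begin{theorem}\label{thm:recip}
The class $\partial\bz_1$ is not torsion. For each character $\chi$ of $\Delta_\ell$ there is an element $\cL_\chi\in\Lambda_{(T)}\otimes_LL(\chi)$ such that
\[ \cL_1\cdot\partial\bz_\ell^\chi=\cL_\chi\cdot\partial\bz_1\qquad\text{in }\cH_{(T)}\otimes_LL(\chi). \]
\end{theorem}

\begin{proof}
For trivial $\chi$ the identity follows from the norm relation, so let $\chi\ne1$. We first express $\tau^p_\chi$ in terms of standard data for $\sigma_x\otimes\chi$.

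At $\ell$, the new vector of $\sigma_x\otimes\chi$ is obtained from $W_x^{\sph}\otimes\chi$ by the usual twisting operator $\Xi$, a Gauss sum of unipotent translations which is independent of $x$. The local representation at $x_0$ is irreducible. So there is an element $\Xi'$ of the Hecke algebra which carries the new vector back to $W^{\sph}\otimes\chi$ at $x_0$. We may take $\Xi'$ to include the projector onto the line spanned by this vector. Then $\Xi'\Xi$ acts on $W_x^{\sph}\otimes\chi$ by a scalar $q(x)$, which is a polynomial in the spherical Hecke eigenvalues at $\ell$, with $q(x_0)=1$.

Since $H$ surjects onto its second factor, we can move all translations of the $\GL_2$ Whittaker function onto the other two components of the datum. Hence, modulo the action of $H$, the datum $q(x)\tau^p_\chi$ is a fixed finite combination of standard data. Its coefficients are constants times powers of $\ell$ with exponents linear in the weights, so they are analytic on $\cC$. Let $\cL_\chi$ be $q^{-1}$ times the corresponding combination of the functions of Theorem \ref{thm:GR} for $\upi\times(\usi\otimes\chi)$. It is meromorphic on $\cC$, and regular at $x_0$.

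Now let $x$ be a geometric point. The Hodge--Tate weights of $\VV_x^-$ are $-j$, $-n_2$, $-n_4$ and $n_1+1$. Exactly one is positive, so $H^1_{\mathrm e}(\Qp,\VV_x^-)$ is a line. The functional $\langle\log(-),\eta_{\mathrm{dR}}\otimes\omega\rangle$ factors through this line, since $\eta_{\mathrm{dR}}$ lies in $\mathbf D_{\mathrm{dR}}(V^{(2)}(\pi_x))$. It is non-zero there; let $\mathbf e_x$ be the vector on which it takes the value 1.

The character $\chi$ is trivial on $G_{\Qp}$. So $\tilde Z_p$, and the constant $C$ of Theorem \ref{thm:reg}, are the same for $\sigma_x$ and $\sigma_x\otimes\chi$. The two vectors $\omega$ differ by a ratio of Gauss sums, which is independent of $x$. We absorb this ratio and $k_{\ell,\chi}$ into $\cL_\chi$. Combining Propositions \ref{prop:classes} and \ref{prop:mult1} with Theorems \ref{thm:reg} and \ref{thm:GR}(i), we find that for almost all $x$,
\[ \partial\bz_1(x)=k'_x\,\cL_1(x)\,\mathbf e_x,\qquad\partial\bz_\ell^\chi(x)=k'_x\,\cL_\chi(x)\,\mathbf e_x,\qquad k'_x=k_x\tilde Z_p(\tau_p)\,C. \]

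By Lemma \ref{lem:Zp}, $k'_x\ne0$ for almost all $x$. The function $\cL_1$ has only finitely many zeros, so $\partial\bz_1$ is not torsion. The stated identity holds at almost all geometric points, hence up to torsion. It is therefore exact in the free module $\cH_{(T)}\otimes_LL(\chi)$.
\end{proof}

\subsection{Application to the Bloch--Kato conjecture}

We drop the running assumptions of this section, and collect the hypotheses of the main theorem:
\begin{itemize}
\item $p$ is odd, and $\psi$ is any Dirichlet character.
\item $\pi$ is a globally generic cuspidal representation of $\GSp_4$ of general type, of weight $(r_1,r_2)$ with $r_1\ge r_2\ge0$. The representation $\sigma$ is generated by a newform of weight $t_2+2$, with $-1\le t_2\le r_1-r_2-1$.
\item $\pi$ and $\sigma$ are unramified and $p$-regular at $p$, and $\pi$ is Klingen-ordinary.
\item $r_2+t_2+2\le j\le r_1+1$. If $2j=r_1+r_2+t_2+3$, then $L(\Pi\times\Sigma\times\psi,\frac12)\ne0$.
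\item $V=V(\pi)^*\otimes V(\sigma)^*(\psi)(-j)$ satisfies (Irr). By Lemma \ref{lem:irr}, this holds if $V(\pi)$ is absolutely irreducible on every open subgroup.
\end{itemize}

\begin{theorem}\label{thm:main}
Under these hypotheses,
\[ \Hf(\QQ,V)=\Hf(\QQ,V^*(1))=0. \]
\end{theorem}

\begin{proof}
Exchanging $V$ and $V^*(1)$ if necessary, we may assume that $2j\ge w-1$. Twisting $\sigma$ by the prime-to-$p$ part of $\psi$, we may assume that $\psi$ has $p$-power conductor. The $L$-value at $s=j+1-\frac w2$ is non-zero. For $s=\frac12$ this is a hypothesis, and for $s\ge1$ it is the non-vanishing theorem for $\GL_4\times\GL_2$ \cite{Sha}. So the constructions of this section apply, with $j_0=j$.

By Lemma \ref{lem:local}, we have $\Sel=\Hf(\QQ,V)$ and $\Sel^*=\Hf(\QQ,V^*(1))$, and (H3) holds. Hypothesis (H1) follows from (Irr), since the Hodge--Tate weights of $V$ are not all equal. Hypothesis (H2) is Lemma \ref{lem:g}.

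The classes of Proposition \ref{prop:classes} satisfy condition (a) of Theorem \ref{thm:criterion}. They satisfy (b) and (c) by Theorem \ref{thm:recip}, because $\cL_1$ is a unit in $\Lambda_{(T)}$. The result follows.
\end{proof}

Decomposing into characters gives the following consequence.

\begin{corollary}
Let $p$, $\pi$ and $\sigma$ be as above, with $V(\pi)$ absolutely irreducible on every open subgroup. Then for every non-central critical $j$ and every finite abelian extension $F/\QQ$, we have
\[ \Hf\big(F,V(\pi)^*\otimes V(\sigma)^*(-j)\big)=0. \]
\end{corollary}

\end{document}
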